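\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\title{Bounding cochains and homological mirror symmetry for torus fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lmm}{Lemma}
\newtheorem{dfn}{Definition}
\newtheorem{rmk}{Remark}
\newtheorem{prp}{Proposition}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\A}{A_{\infty}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cA}{{\cal A}}
\newcommand{\bZ}{{\sf Z}}
\newcommand{\ep}{\epsilon}

\begin{document}
\maketitle

\section{Introduction}

\subsection{Homological mirror symmetry and generation}

A Lagrangian torus fibration $X\to Y$ without singular fibers induces an
integral affine structure on $Y$. From this structure Kontsevich and
Soibelman built a rigid analytic space $Y^{an}$ over the Novikov field
(see [KS]). The Homological Mirror Conjecture ([Ko]) predicts that the Fukaya
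category of $X$ is equivalent to the derived category of coherent sheaves on
$Y^{an}$. When the fibration has no Lagrangian section, the sheaves are
twisted by a gerbe $\beta$ (see [A1]).

The main theorem of [KS] (Section 8.3) is a part of this prediction. Its
symplectic side is the Fukaya-Oh category, in which objects are Lagrangian
multi-sections with local systems and compositions count gradient trees.
The theorem identifies this category with a full subcategory of the derived
category. It assumes a section and a polarization, so that $Y^{an}$ is an
abelian variety up to a finite cover. Abelian varieties were studied further
by Fukaya ([Fu]), and Abouzaid and Smith proved an equivalence for the
standard $4$-torus ([AS]). The most general result is due to Abouzaid
([A2], [A3]). If $\pi_2(Y)=0$, his family Floer functor embeds the Fukaya
category of tautologically unobstructed graded Lagrangian submanifolds fully
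faithfully into $D^b_{coh}(Y^{an},\beta)$.

To turn an embedding into an equivalence one has to produce Lagrangians from
sheaves. In the projective case this can be avoided, because the powers of an
ample line bundle generate the derived category (see [O]). In general there
are no such generators. A generic analytic torus has only line bundles of
degree zero, and a gerbe of infinite order admits no nonzero twisted vector
bundle. Particular vector bundles have been matched with immersed
multi-sections (see [CS], and [OS] for toric surfaces), but we know of no
earlier general result on essential surjectivity.

In this paper we prove the equivalence in the Fukaya-Oh setting, with no
hypothesis on the fibration. We equip objects with bounding cochains in the
sense of [FOOO] and [AJ]. Since multi-sections need not exist, we also admit
the compact immersed Lagrangians defined by generating families. Call the
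resulting $\A$-category $FO^+(X)$. Our main result (Theorem 2) is that
{\it for every Lagrangian torus fibration of a closed symplectic manifold
the mirror functor
$$FO^+(X)\longrightarrow D^b_{coh}(Y^{an},\beta)$$
is fully faithful, and its essential image contains $E\oplus E[1]$ for every
$E$. Hence it is an equivalence after idempotent completion.}
If there is a Lagrangian section, then finite unions of Hamiltonian
deformations of this one section suffice. An example shows that for
multi-sections neither bounding cochains nor idempotents can be omitted.

The idea is the following. As in Block's theory over $\C$ (see [Bl]), one can
try to describe a complex of sheaves by a flat superconnection. A
superconnection gives a bounding cochain only when it is small. One can make
it small by moving the Lagrangians, provided that its matrix is triangular
near every point, for an ordering which may depend on the point. We prove
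that every perfect complex is a summand of such a locally triangular complex.
Locally triangular families of complexes are familiar from Igusa's work on
parametrized Morse theory ([I]). The passage from $E$ to $E\oplus E[1]$ and
the nilpotence argument which we use in gluing go back to Thomason ([TT], [T]).

Two things are not proved here. As in the main theorem of [KS], our
compositions count gradient trees. To transport the result to a category
defined by pseudo-holomorphic polygons one needs a version of the comparison
theorem of [FuO] which includes self-intersections and respects valuations,
and we do not supply it. In particular our theorem does not contain
Abouzaid's. Also, our Lagrangians are immersed, and we do not know whether
embedded ones suffice.

\subsection{Content of the paper}

Section 2 introduces the mirror space, generating families and a resolution
of the structure sheaf. Section 3 contains homological perturbation theory
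with estimates. In Section 4 we define a de Rham category and embed it into
the derived category. In Section 5 we define $FO^+(X)$ and compare it with
the de Rham category. These two sections extend the method of [KS].
Section 6 proves the theorem on locally triangular complexes, which is the
main new step. In Section 7 we prove the main theorem and discuss the example.

\section{Torus fibrations and their mirrors}

\subsection{Rigid analytic space and the gerbe}

Let $X$ be a closed connected symplectic manifold of dimension $2n>0$, and let
$X\to Y$ be a smooth fibration by Lagrangian tori. We denote by $Af$ the sheaf
of affine functions on $Y$ with integral slopes. Let $\Lambda$ be the field
of series $\sum c_jq^{\lambda_j}$ with $c_j\in\C$, $\lambda_j\in\R$,
$\lambda_j\to+\infty$.

For a convex open set $U$ in an affine chart, $\cO(U)$ consists of the series
$\sum_{\ell\in Af(U)}c_\ell q^\ell$, $c_\ell\in\C$, such that $\min_K\ell$
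tends to $+\infty$ along the nonzero terms for every compact $K\subset U$.
Writing $q^{\lambda+m\cdot y}=q^\lambda z^m$, one recognizes the sheaf of
[KS], Section 7.1. It is the direct image of the structure sheaf under the
projection $val:Y^{an}\to Y$.

Choose a finite good cover $(U_j)$ of $Y$, Lagrangian sections $\sigma_j$ over
$U_j$, and functions $g_{jk}=-g_{kj}$ with $\sigma_k=\sigma_j+dg_{jk}$. The
functions $\beta_{jkl}=g_{jk}+g_{kl}+g_{lj}$ define a class
$\beta\in H^2(Y,Af)$. A {\it twisted} module is a collection of $\cO$-modules
$E_j$ on $U_j$ with isomorphisms $E_k\to E_j$, whose composition around a
triple intersection is $q^{\beta_{jkl}}$.

We denote by $D(Y,\beta)$ the full subcategory of perfect complexes in the dg
derived category of twisted modules. It is closed under direct summands, and
$$D(Y,\beta)\simeq D^b_{coh}(Y^{an},\beta).$$
Indeed, the preimages of small polytopes with rational slopes are smooth
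affinoid domains. By Tate's acyclicity theorem $R\,val_*\cO=\cO$, so the
pullback is fully faithful on perfect complexes. By Kiehl's theorem, a bounded
complex with coherent cohomology comes over such a domain from a bounded
complex of finitely generated projective modules. So it is the pullback of
its direct image (see [BGR] for both theorems).

The following standard lemma holds for modules, twisted or not, over any sheaf
of rings on a topological space.

\begin{lmm} Let $O_1,\dots,O_m$ be an open cover, and let $E_m\to\dots\to E_0$
be morphisms in the derived category such that $E_j\to E_{j-1}$ vanishes on
$O_j$. If the cones of these morphisms belong to a thick subcategory, then
so does $E_0$.
\end{lmm}

{\it Proof.} Suppose that the space is $O\cup O'$, that $u:E''\to E'$ vanishes
on $O$, and that $u':E'\to E$ vanishes on $O'$. Then $u$ factors through the
restriction of $E''$ to the closed complement of $O$, extended by zero. This
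object is supported in $O'$, so morphisms from it can be computed on $O'$.
Hence $u'u=0$. By induction $E_m\to E_0$ is zero. Its cone $E_0\oplus E_m[1]$
is an iterated extension of the given cones. $\blacksquare$

\subsection{Generating families}

\begin{dfn} A generating family $(Z,F)$ consists of a submersion $\pi:Z\to Y$
from a closed manifold and a phase $F$. A phase is a collection of sections
$F_j$ of $C^\infty_Z/\pi^{-1}Af$ over $\pi^{-1}(U_j)$ with $F_j=F_k+g_{jk}$.
We require the differential of $F$ along the fibers of $\pi$ to be transversal
to the zero section. A brane is a triple $\bZ=(Z,F,\rho)$, where $\rho$ is a
$\Z$-graded complex local system of finite rank on $Z$.
\end{dfn}

Any phase satisfies the transversality condition after adding a generic small
function. The formula $z\mapsto\sigma_j(\pi(z))+dF_j(z)$ defines a Lagrangian
immersion of the fiberwise critical locus of $F$ into $X$. When $\pi$ is a
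covering we speak of a {\it multi-section}. These are the Lagrangians
used in [KS].

\begin{prp} Non-empty generating families always exist. Non-empty
multi-sections exist iff $\beta$ has finite order.
\end{prp}

{\it Proof.} As $C^\infty_Z$ is fine, a phase exists iff $\pi^*\beta=0$ in
$H^2(Z,\pi^{-1}Af)$. Consider the exact sequence
$0\to\R\to Af\to T^*_{\Z}\to0$. The image of $\beta$ in $H^2(Y,T^*_{\Z})$ is
the obstruction to a smooth section of $X\to Y$, so it vanishes on $X$. Thus
the pullback of $\beta$ to $X$ comes from a class in $H^2(X,\R)$. This class is
a real combination of finitely many integral classes. They all vanish on a
suitable torus bundle $Z\to X$.

Summing the phase of a multi-section of degree $N$ over its sheets gives
$N\beta=0$. Conversely, if $Ng_{jk}=G_j-G_k$ modulo $Af$, then the germs of
solutions of $NF_j=G_j$ in $C^\infty_Y/Af$ form a multi-section of degree
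$N^n$. $\blacksquare$

\subsection{Differential forms with a phase}

Let $\pi:B\to Y$ be a submersion, $F$ a section of $C^\infty_B/\pi^{-1}Af$, and
$\rho$ a graded local system. The germs of functions representing $F$ form a
covering $\widetilde B\to B$ (with uncountably many components). It carries
the tautological function $S$, the value of the germ.

A section of the sheaf $\cA_B(F,\rho)$ over an open set $O$ is a
$\rho$-valued smooth form $\alpha$ on $\widetilde B|_O$ such that
$supp(\alpha)\cap\{S\le a\}$ is proper over $O$ for all $a\in\R$. Its
{\it valuation} $v(\alpha)$ is the infimum of $S$ on its support. Over a
compact set the valuation is bounded below, and series whose valuations tend
to $+\infty$ converge.

Locally we write $\alpha=\sum_f\alpha_fq^f$, where $f$ runs over the
representatives of $F$. The differential acts on the coefficients $\alpha_f$
only, and exponents add under multiplication. We put $\cA_B=\cA_B(0,\C)$ and
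$\cA=\cA_Y$. These are fine sheaves of dg-algebras containing the de Rham
complex. If $(Z,F,\rho)$ is a brane, multiplication by $q^{g_{jk}}$ glues the
complexes $\cA_Z(F_j,\rho)$ to a twisted complex $\cA_Z(F,\rho)$.

\begin{lmm} Let $K\subset B$ be a closed ball in coordinates in which $\pi$ is
affine. Let $i$ be the inclusion into $\cA_B(K)$ of the series with constant
coefficients. There are $\Lambda$-linear operators $p$, $H$ which do not
decrease valuations, such that $pi=1$, $1-ip=dH+Hd$, and $H$ vanishes on
$0$-forms. In particular $\cA_B$ is a resolution of $\pi^{-1}\cO$.
\end{lmm}

{\it Proof.} For $\ell\in Af$ choose a point of $K$, depending only on $d\ell$,
at which $\ell\circ\pi$ is minimal. Apply to the coefficient of $q^\ell$ the
evaluation at this point and the radial homotopy centered there. The function
$\ell\circ\pi$ does not increase along a segment going to the center. So a
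form vanishing on $\{\ell\circ\pi<a\}$ is sent to a form with the same
property. $\blacksquare$

\section{Homological perturbation theory with estimates}

\subsection{Transfer of bounding cochains}

All graded spaces in this subsection are complete with respect to a valuation
$v$. An operator $T$ {\it loses at most $c$} if $v(T\alpha)\ge v(\alpha)-c$
for all $\alpha$. It {\it gains $c$} if it loses at most $-c$. If $T$ gains a
positive amount, then $1+T$ is invertible.

Let ${\cal D}$ be a dg-category, possibly without identity morphisms, with
$v(d\alpha)\ge v(\alpha)$ and $v(\alpha\alpha')\ge v(\alpha)+v(\alpha')$. The
dg-category ${\cal D}^+$ has as objects the pairs $(x,\gamma)$, where $\gamma$
is an endomorphism of $x$ of degree $1$, $v(\gamma)>0$ and
$d\gamma+\gamma^2=0$. Its differential is $d+\partial$, where
$\partial\alpha=\gamma_1\alpha-(-1)^{\deg\alpha}\alpha\gamma_0$.

\begin{dfn} Let $\ep\ge0$. An $\ep$-contraction of a complex $D$ onto a
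complex $(V,m_1)$ consists of chain maps $i:V\to D$, $p:D\to V$ and a homotopy
$H$ with $1-ip=dH+Hd$. We require that $i,p,H$ lose at most $\ep$, and that
$pi$ has an inverse which loses nothing.
\end{dfn}

Suppose that every complex of morphisms of ${\cal D}$ is given an
$\ep$-contraction. The sums over planar binary trees of [KS], Section 6.4
define compositions $m_k$ on the complexes $V$. One places $i$ on the leaves,
the product at the vertices, $H$ on the internal edges and $p$ at the root.
With $H$ at the root, and $I_1=i$, one gets maps $I_k$. Markl proved in [Ma]
that the identity $1-ip=dH+Hd$ alone makes $(m_k)$ an $\A$-category
${\cal V}$ and $(I_k)$ an $\A$-functor ${\cal V}\to{\cal D}$. We normalize
signs as on the bar construction. For $k\ge2$ both $m_k$ and $I_k$ lose at
most $(2k-1)\ep$.

A {\it bounding cochain} on an object $x$ of ${\cal V}$ is an endomorphism $b$
of degree $1$ with
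$$v(b)>10\ep,\qquad\sum_{k\ge1}m_k(b,\dots,b)=0.$$
The pairs $(x,b)$ form an $\A$-category ${\cal V}^+$, whose compositions are
obtained by inserting bounding cochains in all possible ways. In the same way
$I$ induces a functor $I^+:{\cal V}^+\to{\cal D}^+$. It sends $b$ to
$\hat b=\sum I_k(b,\dots,b)$. All these series converge.

\begin{lmm} a) The functor $I^+$ is cohomologically fully faithful.

b) Let $(x,\gamma)\in{\cal D}^+$ and $v(\gamma)>14\ep$. There are a bounding
cochain $b$ with $v(b)\ge v(\gamma)-4\ep$, and an endomorphism $g$ of degree
$0$ with $v(g)>0$, such that $d+\hat b=(1+g)^{-1}(d+\gamma)(1+g)$.
\end{lmm}

{\it Proof.} Summing over trees one finds that $\hat b$ is the unique solution
with $v(\hat b)>\ep$ of
$$\hat b=ib-H(\hat b^2),$$
and that $\sum m_k(b,\dots,b)=m_1b+p(\hat b^2)$. Likewise
$I_1^+=(1+H\partial)^{-1}i$ and $m_1^+=m_1+p\,\partial I_1^+$. Put
$$\bar p=(pi)^{-1}p,\qquad Q=1-i\bar p,\qquad G=QH.$$
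Then $Q$ is an idempotent chain map whose kernel is the image of $i$, and
$Q=dG+Gd$. The operators $\bar p,Q,G$ lose at most $\ep,2\ep,3\ep$
respectively.

a) The cone $V[1]\oplus D$ of $i$ is contracted by the operator
$\kappa(a,\alpha)=(\bar p\alpha,GQ\alpha)$, which loses at most $5\ep$. Since
$v(\hat b)>9\ep$, the differential of the cone of $I_1^+$ differs from that of
the cone of $i$ by an operator which gains more than $7\ep$. Its
anticommutator with $\kappa$ is therefore invertible, and the cone of $I_1^+$
is acyclic.

b) Let $c=v(\gamma)$. The conjugate of $d+\gamma$ by $1+g$ is $d+\gamma'$,
where
$$\gamma'=\gamma+dg+\Theta(g),\qquad
\Theta(g)=((1+g)^{-1}-1)\,dg+(1+g)^{-1}(\gamma g-g\gamma).$$
The map $g\mapsto-G(\gamma+\Theta(g))$ preserves the ball
$v(g)\ge c-3\ep$, and it increases the valuations of differences by at least
$c-6\ep>0$. Let $g$ be its fixed point. Then $Qg=g$, so
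$$dG\gamma'=-dg+dGdg=-dg+dQg=0.$$
Since $\gamma'^2=-d\gamma'$, we have
$\gamma'+H(\gamma'^2)=ip\gamma'+dH\gamma'$. The operator $Q$ sends this element
to $dG\gamma'=0$. Hence $\gamma'+H(\gamma'^2)=ib$ for
$b=\bar p(\gamma'+H(\gamma'^2))$. Here $v(b)\ge c-4\ep$ and $\hat b=\gamma'$.
Finally,
$$i(m_1b+p(\gamma'^2))=d\gamma'+\gamma'^2-Hd(\gamma'^2)=0,$$
and $i$ is injective. $\blacksquare$

\subsection{Smoothing operators}

We use de Rham's regularization. Given complete vector fields
$\zeta_1,\dots,\zeta_N$ on a manifold, put
$\psi_w=e^{w_1\zeta_1}\cdots e^{w_N\zeta_N}$ for $w\in\R^N$. Let $\nu$ be a
smooth probability measure supported in $|w|<\delta$, and let
$$R=\int(\psi_w)_*\,\nu(dw).$$
Cartan's formula along the paths $\psi_{sw}$, $0\le s\le1$, gives an operator
$A$ on smooth forms with $1-R=dA+Ad$. These paths also lift both operators to
coverings and to forms with local coefficients. If the functions $\zeta_jS$
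are bounded, then $R$ and $A$ lose at most $const\cdot\delta$.

If all the maps $w\mapsto\psi_w(z)$ are submersions for $|w|<\delta$, then $R$
takes currents to smooth forms. There is also a fiberwise version. Let the
$\zeta_j$ span the vertical tangent bundle of a proper submersion, and let
$\delta$ be small. Then $R$ and $A$ are linear over forms on the base, and $R$
is a fiberwise integral operator with smooth kernel.

\section{De Rham category and the mirror functor}

\subsection{Kernels}

To a brane $\bZ=(Z,F,\rho)$ we assign the twisted complex of $\cA$-modules
$$\Phi(\bZ)=\pi_*\cA_Z(F,\rho).$$
For two branes let $B=Z_1\times_YZ_0$. The twistings cancel in $F_1-F_0$, which
is therefore a global section of $C^\infty_B$ modulo $Af$. Let $r$ be the
dimension and $o$ the orientation system of the fibers of $Z_0\to Y$. We
denote by ${\cal K}(\bZ_0,\bZ_1)$ the direct image on $Y$ of
$$\cA_B(F_1-F_0,\,Hom(\rho_0,\rho_1)\otimes o)[r],$$
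and call its sections {\it kernels}. Integration along the fibers of $B\to Z_1$
realizes kernels as $\cA$-linear operators $\Phi(\bZ_0)\to\Phi(\bZ_1)$. A
composition of kernels is a kernel, and $v(kk')\ge v(k)+v(k')$.

\begin{dfn} The de Rham category $DR(X)$ has branes as objects and global
kernels as morphisms. For an object $(\bZ,\gamma)$ of $DR^+(X)$ we denote by
$\Phi(\bZ,\gamma)$ the sheaf $\Phi(\bZ)$ with the differential $d+\gamma$.
\end{dfn}

For multi-sections this is the construction of [KS], Sections 8.1 and 8.2.
We call an operator a {\it multiplier} if its composition with any kernel, on
either side, is a kernel. Multiplication by a section of $\cA_Z$ and the
fiberwise operator $A$ of Section 3.2 are multipliers. They act on one
variable of a kernel, with the same estimates as on forms.

\subsection{Full faithfulness}

\begin{prp} The complexes $\Phi(\bZ,\gamma)$ are perfect, and the dg-functor
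$\Phi:DR^+(X)\to D(Y,\beta)$ is cohomologically fully faithful.
\end{prp}

{\it Proof.} We show that near any $y\in Y$ the complex $\Phi(\bZ,\gamma)$ is a
homotopy retract of a finite free complex. Fix $0<\eta<v(\gamma)/3n$.

{\it Step 1}. Write $Z=U\times M$ over a small ball $U\ni y$. Cover $M$ by
finitely many small geodesically convex balls. Let ${\cal C}$ be the \v{C}ech
complex of this cover, with coefficients in the series $\sum c_fq^f$ whose
coefficients are flat sections of $\rho$. It is a bounded complex of free
$\cO_U$-modules of finite rank. A basis vector $e$ corresponds to a non-empty
intersection $M_e$ of balls, a homogeneous flat section of $\rho$, and a
chosen representative $f_e$ of $F$ on $U\times M_e$. Choose $z_e\in M_e$, and
define valuations on $\cA\otimes{\cal C}$ by giving $e$ the weight
$f_e(\cdot,z_e)$.

The \v{C}ech-de Rham argument ([BT], Sections 8, 9) gives homotopy
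equivalences $i:\cA\otimes{\cal C}\to\Phi(\bZ)$ and
$p_0:\Phi(\bZ)\to\cA\otimes{\cal C}$, with $1-ip_0=dH_0+H_0d$. These operators
are built from restrictions, a partition of unity and radial homotopies on the
sets $M_e$, in a number of steps bounded in terms of $\dim M$. So they are
$\cA$-linear, and they move supports only along $M$, by at most a constant
times the mesh of the cover. The differential of $F$ along $M$ is bounded.
Hence for a fine cover they, and the \v{C}ech differential $d_{\cal C}$, lose
at most $\eta/2$.

Take fiberwise smoothing operators which lose at most $\eta/2$, and put
$p=p_0R$, $H=H_0R+A$. Then $1-ip=dH+Hd$, and $i,p,H$ lose at most $\eta$. The
operators $i,p$ have smooth kernels and $H$ is a multiplier. Put
$$i'=(1+H\gamma)^{-1}i,\quad p'=p(1+\gamma H)^{-1},\quad
H'=H(1+\gamma H)^{-1},\quad\theta=d_{\cal C}+p\gamma i'.$$
By the perturbation lemma, which needs no side conditions (see [Cr]),
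$d+\theta$ is a differential on $\cA\otimes{\cal C}$, the maps $i',p'$ are chain
maps between this complex and $\Phi(\bZ,\gamma)$, and
$1-i'p'=[d+\gamma,H']$. Again $i',p'$ have smooth kernels and $H'$ is a
multiplier.

{\it Step 2}. Let $K$ be a closed ball around $y$ on which every weight differs
from its value at $y$ by at most $\eta/2$. Replace the weight of $e$ by the
constant $f_e(y,z_e)+3\eta\deg e$. Now $v(d_{\cal C})\ge\eta$ on $K$. The
components of $p\gamma i'$ lower $\deg e$ by at most $n-1$, so
$v(p\gamma i')\ge v(\gamma)-3n\eta>0$. After rescaling the basis by powers of
$q$, the element $\theta$ is a matrix of positive valuation over $\cA(K)$.

Apply Lemma 3 b), with $\ep=0$, to the contraction of Lemma 2. Its homotopy
vanishes on $0$-forms, so $\hat b$ is a matrix of series with constant
coefficients. Thus near $y$ the complex $(\cA\otimes{\cal C},d+\theta)$ is
isomorphic to $\cA\otimes{\cal C}'$, where ${\cal C}'$ is a bounded complex of
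free $\cO$-modules of finite rank.

{\it Step 3}. The complex $E=\Phi(\bZ,\gamma)$ is locally a homotopy retract of
$\cA\otimes{\cal C}'$, hence it is perfect. Let $E_1=\Phi(\bZ_1,\gamma_1)$, and
let ${\cal K}$ be the complex of kernels from $E$ to $E_1$. Composition with
$i'$ and $p'$ gives chain maps
$${\cal K}\to{\cal H}om_{\cO}({\cal C}',E_1)\to{\cal K}$$
near $y$. Their composite is homotopic to the identity, because $H'$ is a
multiplier. So on cohomology sheaves the map ${\cal K}\to R{\cal H}om(E,E_1)$
is a retract of the isomorphism
${\cal H}om({\cal C}',E_1)\to R{\cal H}om({\cal C}',E_1)$. It is therefore a
quasi-isomorphism. Since ${\cal K}$ is a bounded complex of fine sheaves, its
global sections compute $RHom(E,E_1)$. $\blacksquare$

\section{Fukaya-Oh category with bounding cochains}

\subsection{Morse complexes}

Fix $\ep>0$ and an ordered pair of branes. Let $B=Z_1\times_YZ_0$, and let
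$(\widetilde B,S)$ be the covering associated with $F_1-F_0$. The constants
$\R\subset Af$ act on $\widetilde B$. The form $dS$ descends to a closed
$1$-form $\mu$ on the covering $\bar B=\widetilde B/\R$ of $B$. Its zeros are
the intersection points of the two immersed Lagrangians. The values of $\mu$
on different sheets differ by integral covectors on $Y$, so $|\mu|$ is a proper
function on $\bar B$.

Choose $h\in C^\infty(B)$ with $|h|\le\min(\ep,1)/4$ such that $\mu+dh$ has
non-degenerate zeros. There are finitely many of them. If the Lagrangians are
transversal we take $h=0$. Put $S'=S+h$. Choose a metric on $\bar B$ which
comes from $B$ outside a compact set and is Euclidean in Morse coordinates
near the zeros. We take it generic, so that the Smale condition holds. Let
$\xi$ be the gradient of $S'$, rescaled outside a compact set so as to be
bounded. We write $W^+_x$ and $W^-_x$ for the ascending and descending
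manifolds of a critical point $x\in\widetilde B$.

Outside small balls around the critical points, $|dS'|$ is bounded away from
zero. These balls have bounded size and are uniformly separated. It follows
that

\smallskip
$(*)$ {\it a broken trajectory along which $S'$ grows by at most $a$ has
diameter at most $const\cdot(1+a)$.}
\smallskip

Let $V$ be the Morse-Novikov complex of $S'$, with the same coefficients and
degree shift as for kernels. It consists of series $\sum c_xx$ over critical
points, with finitely many terms below every level. We put $v(x)=S(x)$. The
space $V$ is finite-dimensional over $\Lambda$, and $m_1$ counts gradient lines.

We use the following theorem of Harvey and Minervini, which extends that of
[HL] (see [HM], Section 1 and Lemma 2.3, and [Mi]). Consider a complete Smale
gradient flow for which every broken trajectory meets every slab
$\{a\le S'\le a'\}$ in a compact set. Then the union of the graphs of the flow
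at positive times has locally finite volume. It defines an operator
$H_\infty$ from forms to currents, which moves supports forward along the
flow. On forms whose support meets every set $\{S'\le a\}$ in a compact set,
one has
$$1-i_\infty p=dH_\infty+H_\infty d,\qquad
p(\alpha)=\sum_x\Bigl(\int_{W_x^-}\alpha\Bigr)x,\qquad i_\infty(x)=[W_x^+].$$
Both $p$ and $i_\infty$ are chain maps, and all three operators preserve the
support condition.

By $(*)$ the theorem applies to our flow. To allow local coefficients and
non-orientable manifolds, apply it on the universal cover of each component
and push forward. The resulting sums are locally finite, again by $(*)$.

Choose vector fields spanning $TB$, lift them to $\bar B$, and multiply them by
$(1+|\mu|^2)^{-1/2}$. The resulting fields $\zeta_j$ are bounded together with
their first derivatives, and the functions $\zeta_jS$ are bounded. So for small
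$\delta$ the operator $R$ of Section 3.2 is smoothing on all of
$\widetilde B$. Put
$$i=Ri_\infty,\qquad H=RH_\infty+A.$$

\begin{lmm} For sufficiently small $\delta$ the triple $(i,p,H)$ is an
$\ep$-contraction of $Hom_{DR(X)}(\bZ_0,\bZ_1)$ onto $V$.
\end{lmm}

{\it Proof.} We have $1-ip=(1-R)+R(1-i_\infty p)=dH+Hd$. The operators
$i_\infty,p,H_\infty$ do not lower the infimum of $S'$ on the support, so they
lose at most $\ep/2$. The same bound holds for $R$ and $A$ if $\delta$ is
small.

The coefficient of $x'$ in $pi(x)$ is $\int_{W^-_{x'}}R[W^+_x]$, where $x$ and
$x'$ have the same index. By the Smale condition the closures of $W_x^+$ and
$W_{x'}^-$ are disjoint if $x\ne x'$. If $x=x'$ they meet only at $x$, and
transversally. Consider the pairs with $S'(x')\le S'(x)+1$. By $(*)$, up to the
action of $\R$ only finitely many of them can contribute, and only through
compact parts of these closures. So for small $\delta$ their coefficients are
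$1$ for $x=x'$ and $0$ otherwise. Hence $pi-1$ gains $1/2$. $\blacksquare$

\begin{dfn} Make these choices for every ordered pair of branes. The Fukaya-Oh
category $FO(X)$ is the $\A$-category ${\cal V}$ obtained from $DR(X)$ as in
Section 3.1. We denote by $FO^+(X)$ the category of its objects with bounding
cochains.
\end{dfn}

The condition $v(b)>10\ep$ replaces the usual $v(b)>0$ and compensates for the
perturbations. The number $\ep$ can be as small as we wish.

\subsection{Gradient trees}

Let us check that the compositions count gradient trees. The edges of a
planar binary tree with $k$ leaves are labeled by pairs $j<j'$ of indices from
$\{0,\dots,k\}$. Given branes $\bZ_0,\dots,\bZ_k$, a {\it gradient tree} assigns
to each edge a trajectory of the corresponding field $\xi$. The leaves issue
from critical points $x_1,\dots,x_k$, and the root tends to a critical point
$x_0$. At a vertex the incoming edges end at points $(z',z,f)$ and
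$(z'',z',f')$, where $f,f'$ are germs of phases. The outgoing edge starts at
$(z'',z,f+f')$. For multi-sections these are the trees of [KS], Section 5.2,
except that the metric may depend on the pair of branes. Similar trees for
generating families appear in [HR] and [My].

In a {\it perturbed} tree every edge $e$ other than the root is followed by a
jump $\psi_{w_e}$. An internal edge may instead consist of a partial jump
$\psi_{sw_e}$, $0\le s\le1$. Trees are counted with signs and with the
holonomies of the local systems.

\begin{prp} a) The coefficient of $x_0$ in $m_k(x_1,\dots,x_k)$ is the average,
over independent jumps $w_e$, of the number of rigid perturbed trees.

b) Suppose that the sequence of branes is transversal. This means that $h=0$
for all pairs, and that for all subsequences the spaces of gradient trees of
expected dimension $\le0$, including those with collapsed edges, are cut out
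transversally. Then each given coefficient equals the number of unperturbed
trees when $\delta$ is small enough.
\end{prp}

{\it Proof.} a) The operators $i_\infty,H_\infty,p$ integrate over spaces of
trajectories, while $R$ and $A$ average over jumps and partial jumps. The
jumps on the leaves make all evaluation maps submersive, so the space of all
perturbed trees with variable $(w_e)$ is smooth. The coefficient is the
integral of $\prod\nu(dw_e)$ over this space. It converges absolutely, since
the flows have locally finite volume. By Sard's theorem and the area formula
it is the average of the counts.

b) The total growth of $S$ along a tree is fixed, up to the jumps. By $(*)$ a
sequence of perturbed trees with $w_e\to0$ has a subsequence converging to an
unperturbed tree, possibly broken or with collapsed edges. The last two cases
would give a tree of negative expected dimension. Near each of the finitely
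many remaining trees the implicit function theorem gives exactly one
perturbed tree, with the same sign and holonomy. $\blacksquare$

\medskip

In case b), if generators are rescaled to have valuation zero, a tree gets the
weight $q^{S(x_0)-\sum_{j\ge1}S(x_j)}$. The exponent is the sum of the
variations of $S$ along the edges. This is the weight used in [KS].

\section{Locally triangular complexes}

\subsection{Definition and statement}

Let $\pi:Z\to Y$ be a submersion from a closed manifold, and put
$\cO_Z=\pi^{-1}\cO$. All modules in this section are untwisted.

\begin{dfn} Let $W$ be a finite-dimensional graded vector space with a
homogeneous basis, and $U\subset Z$ an open set. A matrix
$\gamma\in\cA_Z(U)\otimes End(W)$ is locally triangular if every point has a
neighborhood on which $\gamma$ is strictly triangular for some ordering of the
basis. If moreover $\deg\gamma=1$ and $d\gamma+\gamma^2=0$, we call
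$(\cA_Z\otimes W,d+\gamma)$ a locally triangular complex on $U$.
\end{dfn}

Such a complex is locally an iterated extension of shifts of $\cA_Z$. By
Lemma 2 it is a perfect complex of $\cO_Z$-modules. Moreover, $\cA_Z$-linear
maps between two such complexes compute the morphisms in the derived
category. This holds locally by induction on the rank, and then globally
because the sheaves of maps are fine.

Shifts and cones of locally triangular complexes are locally triangular.
Hence, up to isomorphism, these complexes form a full triangulated
subcategory ${\cal N}(U)$ of the derived category of $\cO_Z|_U$-modules.
Their direct summands form a thick subcategory $\overline{\cal N}(U)$. If
$G\in\overline{\cal N}(U)$ then $G\oplus G[1]\in{\cal N}(U)$, since this is the
cone of the projector complementary to $G$.

\begin{thm} Every perfect complex of $\cO_Z$-modules belongs to
$\overline{\cal N}(Z)$.
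\end{thm}

\subsection{Gluing}

We need a way to remove a contractible complex. Let $\gamma$ be a locally
triangular matrix of degree $1$, not necessarily flat, and let
$\nabla=d+\gamma$. Denote by $C(\gamma)$ the module
$(\cA_Z\otimes W)\oplus(\cA_Z\otimes W)[1]$ with the differential
$$\begin{pmatrix}\nabla&1\\-\nabla^2&-\nabla\end{pmatrix}.$$
Its square is zero. Suppose that on some open set $\gamma$ takes each basis
vector $w_a$ into the span of the later ones. Then the same holds for
$\nabla^2=d\gamma+\gamma^2$, and $C(\gamma)$ is triangular there for the ordering
$w_1[1],w_1,w_2[1],w_2,\dots$ So $C(\gamma)$ is a locally triangular complex.
For flat $\gamma$ it is the cone of the identity.

\begin{lmm} For open sets $U,U'\subset Z$ there is an open cover
$U\cup U'=O_0\cup O_1$ with the following property. Let $G$ be a complex on
$U\cup U'$ with $G|_U\in{\cal N}(U)$ and $G|_{U'}\in{\cal N}(U')$. Then there is
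a morphism $G\to N$, with $N\in{\cal N}(U\cup U')$, which is split injective on
$O_0$ and on $O_1$.
\end{lmm}

{\it Proof.} Choose a smooth function $\tau:U\cup U'\to[-1,6]$, equal to $-1$
outside $U'$ and to $6$ outside $U$. For $0\le j\le4$ let $t_j$ be a smooth
function of $\tau$ which is $0$ for $\tau\le j+1/3$ and $1$ for
$\tau\ge j+2/3$. Put $O_0=\{\tau<13/3\}$ and $O_1=\{\tau>11/3\}$.

Represent $G$ by locally triangular complexes $P$ on $U$ and $P'$ on $U'$, with
matrices $\gamma$ and $\gamma'$. On $U\cap U'$ the identity of $G$ is
represented by mutually inverse homotopy equivalences $\varphi:P\to P'$ and
$\varphi':P'\to P$. Let $M=P\oplus P'$, with differential $D$, and let $e,e'$
be its projectors onto $P,P'$. Put
$$u_1=u_3=\begin{pmatrix}0&-\varphi'\\0&0\end{pmatrix},\qquad
u_2=\begin{pmatrix}0&0\\\varphi&0\end{pmatrix}.$$
As in Whitehead's lemma, the automorphism $g=(1+u_3)(1+u_2)(1+u_1)$ of $M$ is
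homotopic to $\begin{pmatrix}0&-\varphi'\\\varphi&0\end{pmatrix}$. Hence
$e-ge'g^{-1}=[D,\chi]$ for some $\chi$ of degree $-1$.

Now interpolate, setting
$$g_t=(1+t_3u_3)(1+t_2u_2)(1+t_1u_1),\qquad D_t=g_tDg_t^{-1}.$$
Where one of $t_1,t_2,t_3$ varies, the earlier ones equal $1$ and the later
ones vanish. Since $u_j$ is closed and $u_j^2=0$, this gives
$$D_t=D-dt_1\,u_1-dt_2\,u_2-dt_3\,u_3.$$
Near any point at most one of the last three terms is nonzero. So $D_t$ is
locally block triangular, with diagonal blocks $P$ and $P'$. Thus
$M_t=(M,D_t)$ is a locally triangular complex. Its closed endomorphism
$$e_t=g_te'g_t^{-1}+[D_t,t_3\chi]$$
equals $e'$ for $\tau<4/3$ and $e$ for $\tau>11/3$. Define
$$N=\begin{cases}
P\oplus P[1]\oplus C(t_0\gamma')&\mbox{on }\{\tau<4/3\},\\
Cone(e_t:M_t\to M_t)&\mbox{on }\{2/3<\tau<13/3\},\\
C((1-t_4)\gamma)\oplus P'\oplus P'[1]&\mbox{on }\{\tau>11/3\}.
\end{cases}$$
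The matrices $t_0\gamma'$ and $(1-t_4)\gamma$ are extended by zero. The three
formulas use the same based space and agree on the overlaps. So $N$ is a
locally triangular complex on $U\cup U'$.

On $O_0$ define $\iota_0:P\to N$ by $a\mapsto(g_ta,0)$. It has the left inverse
$$(m,m')\mapsto e\,g_t^{-1}(m+t_3\chi m'),$$
which is a chain map for the cone differential
$(m,m')\mapsto(D_tm+e_tm',-D_tm')$. For $\tau<4/3$ these two maps are the
inclusion of the summand $P$ and the projection onto it. On $O_1$ let
$\iota_1:P'\to N$ be the inclusion of the summand. On $O_0\cap O_1$ we have
$g_t=g$, so $\iota_0$ is homotopic to $\iota_1\varphi$. By the Mayer-Vietoris
sequence, $\iota_0$ and $\iota_1$ are the restrictions of a morphism $G\to N$
in the derived category. $\blacksquare$

\subsection{Proof of Theorem 1}

A perfect complex $G$ is locally a summand of a bounded complex of free modules
of finite rank. Such a complex is triangular for the ordering by degree. Since
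$Z$ is compact, it suffices to show that $G|_U\in\overline{\cal N}(U)$ and
$G|_{U'}\in\overline{\cal N}(U')$ imply
$G|_{U\cup U'}\in\overline{\cal N}(U\cup U')$.

Work on $U\cup U'$. The complex $E_0=G\oplus G[1]$ satisfies the hypothesis of
Lemma 5, which gives an exact triangle $E_1\to E_0\to N_0$. The complex $E_1$
satisfies the hypothesis too, because ${\cal N}(U)$ and ${\cal N}(U')$ are
triangulated. So we get a second triangle $E_2\to E_1\to N_1$. The morphisms
$E_2\to E_1$ and $E_1\to E_0$ vanish on $O_0$ and on $O_1$. By Lemma 1 the
complex $E_0$, and hence $G$, belongs to $\overline{\cal N}(U\cup U')$.
$\blacksquare$

\section{Homological mirror conjecture}

\subsection{From triangular complexes to small deformations}

Fix a non-empty generating family $(Z,F)$. By Lemma 2 the complex
$\cA_Z(F,\C)$ is a resolution of a twisted invertible $\cO_Z$-module
${\cal L}$. We call a brane {\it elementary} if it is a finite disjoint union
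of branes $(Z,F+f_a,\C[k_a])$, with $f_a\in C^\infty(Z)$ and $k_a\in\Z$.

For $c>0$ let ${\cal T}_c\subset D(Y,\beta)$ be the full subcategory of objects
isomorphic to some $\Phi(\bZ,\gamma)$ with $\bZ$ elementary and $v(\gamma)>c$.
It is triangulated. Indeed, by Proposition 2 any morphism is represented by a
closed kernel $k$. For large $\lambda$ we have $v(q^\lambda k)>c$, and the cone
of $q^\lambda k$ is given by a disjoint union of branes with a block
triangular $\gamma$.

\begin{prp} If $N$ is a locally triangular complex on $Z$, then
$R\pi_*({\cal L}\otimes N)$ belongs to ${\cal T}_c$ for every $c$.
\end{prp}

{\it Proof.} Let $(w_a)$ be the basis of $N$ and $(\gamma_{aa'})$ its matrix.
Choose a finite open cover $(O_s)$ of $Z$ and integers $r_s(a)$ such that
$\gamma_{aa'}$ vanishes on $O_s$ unless $r_s(a)>r_s(a')$. Take a partition of
unity $(\chi_s)$ subordinate to the cover, and put
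$$f_a=\lambda\sum_s\chi_s\,r_s(a).$$
On the support of $\gamma_{aa'}$ we have $f_a-f_{a'}\ge\lambda$. As $Z$ is
compact, $v(\gamma_{aa'})>-\infty$. Choose $\lambda$ so that
$v(\gamma_{aa'})+\lambda>c+2$ for all $a,a'$. Then change each $f_a$ by less
than $1/2$ to make $F+f_a$ a generating family.

Let $\bZ$ be the union of the branes $(Z,F+f_a,\C[-\deg w_a])$. Multiplication
by the $q^{f_a}$ identifies $R\pi_*({\cal L}\otimes N)$ with
$(\Phi(\bZ),d+\gamma)$. Here $\gamma$ acts as a multiplier which gains more than
$c+1$. For multi-sections it is already a kernel, and we are done.

In general, take fiberwise smoothing operators $R,A$ on $\Phi(\bZ)$ which lose
at most $1/2$. The operator identities $(d+\gamma)^2=0$ and $1-R=dA+Ad$ give
$$(1+A\gamma)(d+\gamma)=d\,(1+A\gamma)+R\gamma.$$
So $d+\gamma$ is conjugate to $d+\gamma'$, where
$\gamma'=R\gamma(1+A\gamma)^{-1}$. This is a kernel, and $v(\gamma')>c$.
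$\blacksquare$

\subsection{Homological mirror symmetry for torus fibrations}

The mirror functor is the composition
$$FO^+(X)\stackrel{I^+}{\longrightarrow}DR^+(X)
\stackrel{\Phi}{\longrightarrow}D(Y,\beta)\simeq D^b_{coh}(Y^{an},\beta).$$

\begin{thm} Let $X\to Y$ be any Lagrangian torus fibration of a closed
connected symplectic manifold, and let $\ep>0$.

a) The mirror functor is cohomologically fully faithful.

b) Fix a non-empty generating family $(Z,F)$. For every
$E\in D^b_{coh}(Y^{an},\beta)$ the object $E\oplus E[1]$ is the mirror of an
elementary brane with a bounding cochain. The valuation of this cochain can be
made arbitrarily large.

c) The idempotent completion of $FO^+(X)$ is equivalent to
$D^b_{coh}(Y^{an},\beta)$. If $\beta$ has finite order, the same is true for
the full subcategory of multi-sections. If there is a Lagrangian section, it
is true for the full subcategory of finite unions of its Hamiltonian
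deformations.
\end{thm}

{\it Proof.} Part a) follows from Lemmas 3 a) and 4 and Proposition 2.

To prove b), take $c>14\ep$. Let $\overline{\cal T}_c$ be the thick subcategory
of direct summands of objects of ${\cal T}_c$. For any $E\in D(Y,\beta)$ the
complex ${\cal L}^{-1}\otimes\pi^{-1}E$ is an untwisted perfect complex of
$\cO_Z$-modules. By Theorem 1 it is a summand of a locally triangular complex.
Proposition 4 then gives
$$R\pi_*\pi^{-1}E\in\overline{\cal T}_c.$$

Cover $Y$ by open sets $O_1,\dots,O_m$ over which $\pi$ has sections.
Restriction to a section splits the morphism $E\to R\pi_*\pi^{-1}E$ on each
$O_j$. Put $E_0=E$, and define perfect complexes $E_j$ by the exact triangles
$$E_j\to E_{j-1}\to R\pi_*\pi^{-1}E_{j-1}.$$
Then $E_j\to E_{j-1}$ vanishes on $O_j$, and Lemma 1 gives
$E\in\overline{\cal T}_c$. Taking the cone of the complementary projector, we
get $E\oplus E[1]\simeq\Phi(\bZ,\gamma)$ with $\bZ$ elementary and
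$v(\gamma)>c$. By Lemma 3 b) this complex is isomorphic to
$\Phi(\bZ,\hat b)$ for a bounding cochain $b$ with $v(b)>c-4\ep$.

Part c) follows from a), b) and Proposition 1. In the last two cases one takes
for $(Z,F)$ a multi-section or a section. $\blacksquare$

\begin{rmk} By part c), the idempotent completion of $FO^+(X)$ is independent
of $\ep$ and of all the other choices. When $\pi_2(Y)=0$, the theorem of [A3]
shows that it contains the Fukaya category of tautologically unobstructed
graded Lagrangian submanifolds as a full subcategory.
\end{rmk}

\subsection{Example: a generic torus}

Let $Y=\R^n/\Gamma$, $n\ge2$, where the $n^2$ coordinates of a basis of
$\Gamma$ are linearly independent over $\Q$. Let $X=T^*Y/T^*_{\Z}$, so that
$\beta=0$. Let $E$ be the skyscraper sheaf of a point of $Y^{an}$.

\begin{prp} a) The sheaf $E$ does not belong to the thick subcategory generated
by the mirrors of multi-sections with $b=0$.

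b) The sheaf $E$ is not the mirror of a multi-section with any bounding
cochain.
\end{prp}

{\it Proof.} A connected multi-section is given by a subgroup
$\Gamma'\subset\Gamma$ of finite index and a function $f$ on $\R^n$ such that
$f(y+u)-f(y)=m(u)\cdot y+const$ for $u\in\Gamma'$, with $m(u)\in\Z^n$. Since
translations commute, $m(u)\cdot u'=m(u')\cdot u$. Take for $u,u'$ multiples of
different basis vectors. Our assumption on $\Gamma$ then gives $m=0$.

a) It follows that the mirrors in question are sums of shifts of bundles
associated with $\Lambda$-local systems on $Y$. The field $\Lambda$ is
algebraically closed, so these bundles are iterated extensions of the line
bundles $\cO_\chi$ given by characters $\chi:\Gamma\to\Lambda^*$. A section
$\sum a_mz^m$ of $\cO_\chi$ satisfies $a_mq^{m\cdot u}=\chi(u)a_m$ for all
$u\in\Gamma$, so it has at most one term. Therefore every nonzero morphism
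$\cO_\chi\to\cO_{\chi'}$ is an isomorphism. By induction on the length, the
iterated extensions of these line bundles are closed under kernels and
cokernels. Complexes with such cohomology sheaves form a thick subcategory,
and it does not contain $E$.

b) As $m=0$, every connected multi-section is homotopic to a covering of the
zero section. The zero section has self-intersection $0$. Hence the Morse
complex between the zero section and any multi-section has Euler
characteristic $0$, for any bounding cochain. But $RHom(\cO,E)$ has Euler
characteristic $1$, so Theorem 2 a) gives the claim. $\blacksquare$

\medskip

Thus the functor of [KS] does not generate the derived category in this
example, and the statement of Theorem 2 for multi-sections needs both
bounding cochains and idempotents. We do not know whether idempotents are
still needed when all generating families are allowed.

\vspace{10mm}

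{\bf References}

\begin{description}
\item[{[A1]}] M. Abouzaid, Family Floer cohomology and mirror symmetry,
Proc. ICM 2014, arXiv:1404.2659.
\item[{[A2]}] M. Abouzaid, The family Floer functor is faithful,
J. Eur. Math. Soc. 19 (2017), 2139-2217.
\item[{[A3]}] M. Abouzaid, Homological mirror symmetry without correction,
J. Amer. Math. Soc. 34 (2021), 1059-1173.
\item[{[AJ]}] M. Akaho, D. Joyce, Immersed Lagrangian Floer theory,
J. Diff. Geom. 86 (2010).
\item[{[AS]}] M. Abouzaid, I. Smith, Homological mirror symmetry for the
4-torus, Duke Math. J. 152 (2010).
\item[{[BGR]}] S. Bosch, U. G\"untzer, R. Remmert, Non-Archimedean analysis,
Springer, 1984.
\item[{[Bl]}] J. Block, Duality and equivalence of module categories in
noncommutative geometry, CRM Proc. Lecture Notes 50 (2010).
\item[{[BT]}] R. Bott, L. Tu, Differential forms in algebraic topology,
Springer, 1982.
\item[{[Cr]}] M. Crainic, On the perturbation lemma, and deformations,
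math/0403266.
\item[{[CS]}] K. Chan, Y.-H. Suen, SYZ transforms for immersed Lagrangian
multi-sections, arXiv:1712.02586.
\item[{[FOOO]}] K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, Lagrangian intersection
Floer theory: anomaly and obstruction, AMS/IP, 2009.
\item[{[Fu]}] K. Fukaya, Mirror symmetry of abelian varieties and multi-theta
functions, J. Algebraic Geom. 11 (2002).
\item[{[FuO]}] K. Fukaya, Y.-G. Oh, Zero-loop open strings in the cotangent
bundle and Morse homotopy, Asian J. Math. 1 (1997).
\item[{[HL]}] F. R. Harvey, H. B. Lawson, Finite volume flows and Morse theory,
Ann. of Math. 153 (2001).
\item[{[HM]}] F. R. Harvey, G. Minervini, Morse Novikov theory and cohomology
with forward supports, Math. Ann. 335 (2006), math/0212295.
\item[{[HR]}] M. B. Henry, D. Rutherford, A combinatorial DGA for Legendrian
knots from generating families, arXiv:1106.3357.
\item[{[I]}] K. Igusa, Twisting cochains and higher torsion, math/0212383.
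\item[{[Ko]}] M. Kontsevich, Homological algebra of mirror symmetry,
Proc. ICM 1994, alg-geom/9411018.
\item[{[KS]}] M. Kontsevich, Y. Soibelman, Homological mirror symmetry and
torus fibrations, math/0011041.
\item[{[Ma]}] M. Markl, Transferring $\A$ (strongly homotopy associative)
structures, math/0401007.
\item[{[Mi]}] G. Minervini, A current approach to Morse and Novikov theories,
Rend. Mat. Appl. 36 (2015).
\item[{[My]}] Z. Myer, A product structure on generating family cohomology for
Legendrian submanifolds, arXiv:1712.00364.
\item[{[O]}] D. Orlov, Remarks on generators and dimensions of triangulated
categories, Moscow Math. J. 9 (2009).
\item[{[OS]}] Y.-G. Oh, Y.-H. Suen, Lagrangian multi-sections and their toric
equivariant mirror, arXiv:2211.12191.
\item[{[T]}] R. Thomason, The classification of triangulated subcategories,
Compositio Math. 105 (1997).
\item[{[TT]}] R. Thomason, T. Trobaugh, Higher algebraic K-theory of schemes
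and of derived categories, The Grothendieck Festschrift III, Birkh\"auser, 1990.
\end{description}

\end{document}
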